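\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{microtype}
\usepackage{thm-restate}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{claim}{Claim}
\numberwithin{equation}{section}
\newcommand{\Ostar}[1]{O^*(#1)}
\newcommand{\dca}{\textnormal{\textsc{DCA}}}
\newcommand{\sta}{\textnormal{\textsc{List $(S,T)$-Augmentation}}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcounter{problem}[section]
\renewcommand{\theproblem}{\thesection.\arabic{problem}}
\newcommand{\boxproblem}[3]{%
  \begin{center}\refstepcounter{problem}%
  \fbox{\begin{minipage}{0.94\linewidth}
  {\centering\scshape Problem~\theproblem: #1\par}\smallskip\hrule\medskip
  \textbf{Input:} #2\par\smallskip
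  \textbf{Task:} #3\par\smallskip
  \textbf{Parameter:} $k$.
  \end{minipage}}\end{center}}

\title{Fixed-Parameter Algorithms for Directed Connectivity Augmentation\\
with Arbitrary Target Connectivity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In \textsc{Directed Connectivity Augmentation}, we must make a digraph $\lambda$-edge-connected or $\lambda$-vertex-connected by choosing at most $k$ new edges from a given set of links.
The case $\lambda=1$ is fixed-parameter tractable in $k$ (Klinkby, Misra, and Saurabh, SODA 2021), and Korhonen and Thorup (2026) gave fixed-parameter algorithms for undirected graphs.
We show that both directed problems are fixed-parameter tractable in $k$ alone, with $\lambda$ part of the input and no assumption on the input digraph.
Our algorithm is deterministic and runs in $\Ostar{2^{O(k^8\log k)}}$ time.
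It applies more generally to the $(S,T)$-connectivity model of Frank and Jord\'an, and it gives a parameterized approximation scheme for weighted links.
The proof extends to all connectivities the splitting-off approach of Koana and Kumabe for $\lambda=1$.
\end{abstract}

\section{Introduction}
\label{sec:introduction}

Connectivity augmentation in digraphs is the task of protecting a directed network against failures by buying a few new edges.
A digraph is \emph{$\lambda$-edge-connected} if it has $\lambda$ edge-disjoint paths from each vertex to each other vertex.
It is \emph{$\lambda$-vertex-connected} if it has more than $\lambda$ vertices and stays strongly connected whenever fewer than $\lambda$ vertices are deleted.
The edges on offer are called \emph{links}, and $G+F$ denotes the digraph $G$ with the links of $F$ added.
Parallel edges and links are allowed.
Our subject is the following pair of problems.

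\boxproblem{Directed Connectivity Augmentation (DCA)}
{A digraph $G$, a set $L$ of links on $V(G)$, and integers $\lambda\ge1$ and $k\ge0$.}
{Find $F\subseteq L$ with $|F|\le k$ such that $G+F$ is $\lambda$-edge-connected (\emph{edge version}) or $\lambda$-vertex-connected (\emph{vertex version}), or report that there is none.}

Both versions are NP-hard, since taking $\lambda=1$, $E(G)=\emptyset$, and $k=|V(G)|$ gives \textsc{Directed Hamiltonian Cycle}.
Exhaustive search takes $\Ostar{|L|^k}$ time.\footnote{Throughout, $\Ostar{\cdot}$ hides a polynomial in the input length whose degree is an absolute constant.}

The undirected counterparts are now known to be tractable for every target.
Marx and V\'egh~\cite{marx2015} treated the problem of raising edge-connectivity by one, and Carmesin and Ramanujan~\cite{carmesin2026} treated arbitrary input graphs with $\lambda\le4$.
Korhonen and Thorup~\cite{korhonen2026} then proved that the undirected edge version is fixed-parameter tractable in $k$, and the undirected vertex version in $k+\lambda$.

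For digraphs, the published results concern $\lambda=1$, where the problem is called \textsc{Strong Connectivity Augmentation}.
Guo and Uhlmann~\cite{guo2010} raised the question of its fixed-parameter tractability, and Klinkby, Misra, and Saurabh~\cite{klinkby2021} settled it.
Koana and Kumabe~\cite{koana2026strong} recently obtained single-exponential algorithms and polynomial kernels.
To our knowledge, the parameterized complexity of \dca\ on arbitrary digraphs has been open for every $\lambda\ge2$.

\subsection{Our contributions}
\label{subsec:results}

We settle both versions for all targets, and the parameter does not need to include $\lambda$.

\begin{restatable}{theorem}{maintheorem}
\label{thm:main}
The edge version and the vertex version of \dca\ can be solved deterministically in $\Ostar{2^{O(k^8\log k)}}$ time.
\end{restatable}

We handle the two versions together in the model of Frank and Jord\'an~\cite{frank1995}.
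Let $S,T\subseteq V(G)$ be vertex sets, which may overlap.
A link set $F$ is \emph{feasible} if $G+F$ has $\lambda$ edge-disjoint $s$-to-$t$ paths for all $s\in S$ and $t\in T$ with $s\ne t$.
We also let each new edge come from its own list, which will be useful for weights.

\boxproblem{List $(S,T)$-Augmentation}
{A digraph $G$, sets $S,T\subseteq V(G)$, a set $L$ of links with tails in $S$ and heads in $T$, integers $\lambda$ and $k$, and lists $L_1,\dots,L_q\subseteq L$ with $q\le k$.}
{Find a \emph{solution}, that is, a feasible set $F\subseteq L$ with an injection $\iota\colon F\to\{1,\dots,q\}$ such that $f\in L_{\iota(f)}$ for all $f\in F$, or report that there is none.}

\begin{restatable}{theorem}{listtheorem}
\label{thm:list}
\sta\ can be solved deterministically in $\Ostar{2^{O(k^8\log k)}}$ time.
\end{restatable}

\paragraph{Splitting.}
Our starting point is the idea of Koana and Kumabe~\cite{koana2026strong} for $\lambda=1$.
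They take the $O(k)$ sources and sinks of an acyclic $G$ as terminals.
Mader's splitting theorem~\cite{mader1982} then breaks a solution into terminal-to-terminal paths that share no link, and each path can be exchanged for a shortest one.
To apply Mader's theorem, they balance the degrees by duplicating edges of $G$.
This is harmless for $\lambda=1$, but for $\lambda\ge2$ it changes the problem.
Moreover, the paths now compete for the edges of $G$, so they cannot be exchanged independently.

We keep the $O(k)$ terminals and replace Mader's theorem by a splitting lemma that needs no degree condition (Lemma~\ref{lem:splitting}).
Applying it repeatedly extracts from a solution a sequence of links, called a \emph{route}, that can be traded for one edge from its first tail to its last head.
When the route cannot be extended any further, the allowed positions for these two ends can be learned with few guesses.

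\paragraph{Algorithms.}
Instead of a shortest path, we look for $k^2$ candidate routes by a maximum flow in a layered network.
If they exist and their ends are in allowed positions, then a mixture of their links can replace the unknown route.
If an end is misplaced, we learn more about the allowed positions.
If the flow is too small, we obtain a cut that separates two consecutive links of the unknown route in a new way.
The last two events can occur only polynomially many times in $k$, which bounds the depth of the search.

The replacement respects the lists, and this gives the following result for weighted links.

\begin{restatable}{theorem}{weighttheorem}
\label{thm:weights}
Consider a yes-instance of either version of \dca\ with weights $w\colon L\to\mathbb Z_{\ge0}$, and let $\mathrm{opt}$ be the least weight of a valid augmentation with at most $k$ links.
For every $\varepsilon>0$, a valid augmentation with at most $k$ links and weight at most $(1+\varepsilon)\mathrm{opt}$ can be found in $\Ostar{(1+1/\varepsilon)^k\,2^{O(k^8\log k)}}$ time.
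If $w$ takes $p$ distinct values, one of weight $\mathrm{opt}$ can be found in $\Ostar{p^k\,2^{O(k^8\log k)}}$ time.
\end{restatable}

We do not obtain an exact fixed-parameter algorithm for arbitrary weights.

\subsection{Related work}
\label{subsec:related}

When any edge may be added, directed augmentation is solvable in polynomial time.
This is due to Eswaran and Tarjan~\cite{eswaran1976} for $\lambda=1$, to Frank~\cite{frank1992} for edge-connectivity, and to Frank and Jord\'an~\cite{frank1995} for vertex-connectivity and $(S,T)$-connectivity.
Cheriyan and Laekhanukit~\cite{cheriyan2013} studied approximation algorithms for $(S,T)$-connectivity with link costs.
Belgi and Nutov~\cite{belgi2026} recently gave a $13/4$-approximation for raising the vertex-connectivity of a digraph by one.
Bessy et al.~\cite{bessy2026} showed that a plane variant of the case $\lambda=1$ is fixed-parameter tractable.

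In undirected graphs, single-exponential algorithms are known for raising edge-connectivity by one~\cite{basavaraju2014}, for raising vertex-connectivity from two to three~\cite{nutov2024}, and for reaching vertex-connectivity two from any input~\cite{koana2026two}.
The merging of consecutive links into one also appears in the metric instances of Marx and V\'egh~\cite{marx2015}.

We use three further ideas from the literature.
Branching on a small set of links that meets some solution is the strategy of~\cite{carmesin2026,korhonen2026}.
Those papers find the set by showing that single links are dominated by others, whereas we exchange a whole route at once.
The argument in Lemma~\ref{lem:region}, where excluding a vertex from the closest minimum cut raises the cut value, comes from the theory of important separators~\cite{marx2006,chen2009} and is also used in~\cite{korhonen2026}.
Our terminals are found by iterative compression~\cite{reed2004}.
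The proofs below rely only on submodularity and on standard facts about flows.

\paragraph{Organization.}
Section~\ref{sec:splitting} proves the splitting lemma and extracts a route from a solution.
Section~\ref{sec:algorithms} shows how to replace this route and derives Theorems~\ref{thm:main}, \ref{thm:list}, and~\ref{thm:weights}.
Section~\ref{sec:conclusion} lists open questions.

\section{Splitting off a route}
\label{sec:splitting}

Fix an instance of \sta.
Since $k$ is only an upper bound on $q$, we may assume $k\ge2$.
Put $V:=V(G)$ and $N:=k^2$.

An ordered pair $(x,y)$, or an edge $xy$, \emph{enters} a set $X\subseteq V$ if $x\notin X$ and $y\in X$.
In this case we also call $X$ an \emph{$(x,y)$-set}.
Let $d_H(X)$ be the number of edges of a digraph $H$ that enter $X$.
This function is submodular:
\begin{equation}
\label{eq:submodular}
d_H(X\cap W)+d_H(X\cup W)\le d_H(X)+d_H(W).
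\end{equation}
A \emph{cut} is a set $X\subseteq V$ with $X\cap T\ne\emptyset$ and $S\not\subseteq X$.
For $K\subseteq L$, let $\cD(K)$ be the family of cuts $X$ with $d_{G+K}(X)<\lambda$.
By Menger's theorem, $K$ is feasible exactly when $\cD(K)=\emptyset$.
We assume that
\begin{equation}
\label{eq:lower}
d_G(X)\ge\lambda-k\qquad\text{for every cut }X.
\end{equation}
This can be tested by flows, and if it fails there is no solution.

For $Z\subseteq V$, write $Z_S:=Z\cap S$ and $Z_T:=Z\cap T$.
We call $Z$ a \emph{terminal set} if every member of $\cD(\emptyset)$ contains a vertex of $Z_T$ and misses a vertex of $Z_S$.
Fix a terminal set $Z$ for the rest of this section.

The \emph{reversed instance} is obtained by reversing all edges and links and exchanging $S$ with $T$.
Its cuts are the complements of the original cuts, with the same values, and $Z$ is again a terminal set.
Thus every statement about heads has a mirror image about tails.

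\paragraph{Splitting two links.}
Call $K\subseteq L$ \emph{almost feasible} if $\cD(K)\ne\emptyset$, every member $W$ of $\cD(K)$ has $d_{G+K}(W)=\lambda-1$, and some pair in $S\times T$ enters all members.
In this case the intersection and the union of two members are cuts, so they have value at least $\lambda-1$, and by~\eqref{eq:submodular} they are members too.
Hence $\cD(K)$ has a smallest member $X_K$ and a largest member $Y_K$.
Adding any edge $uv$ with $u\notin Y_K$ and $v\in X_K$ to $G+K$ achieves the required connectivity.
The next lemma finds a link $xy\in K$ such that the two edges $uv$ and $xy$ can be replaced by the single edge $uy$.

\begin{lemma}[Splitting]
\label{lem:splitting}
Let $K$ be almost feasible and put $X:=X_K$.
Suppose that $X\cap Z\subseteq X'\subsetneq X$ and $d_G(X')\le d_G(X)$.
Then there is a link $g=xy\in K$ with $x\in X\setminus X'$ and $y\in X'$ such that $K\setminus\{g\}$ is almost feasible, $Y_{K\setminus\{g\}}=Y_K$, and $y\in X_{K\setminus\{g\}}\subseteq X$.
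\end{lemma}

\begin{proof}
Let $H:=G+K$, and let $O$ be the set of links of $K$ from $X\setminus X'$ to $X'$.
A link that enters $X'$ either enters $X$ or belongs to $O$.
Together with $d_G(X')\le d_G(X)$, this gives
\begin{equation}
\label{eq:start}
d_H(X')\le\lambda-1+|O|.
\end{equation}
Call $W\subseteq V$ an \emph{obstacle} if $d_H(W)\le\lambda$ and $S\subseteq W\cup X$.

\begin{claim}
Some link of $O$ enters no obstacle.
\end{claim}

\begin{proof}[Proof of the claim]
Suppose that each $g\in O$ enters an obstacle $W_g$.
We construct a member of $\cD(K)$ strictly inside $X$.

The set $X'\cap T$ is nonempty because it contains $X\cap Z_T$.
Choose $h\in X'\cap T$ so that $O_h:=\{g\in O:h\in W_g\}$ is as large as possible, and put
\[
X'':=X'\cap\bigcap_{g\in O_h}W_g .
\]
Let $O''$ consist of the links of $O$ whose heads lie in $X''$.
The head of a link $g\in O''$ lies in $X'\cap T$, in $W_g$, and in $W_{g'}$ for all $g'\in O_h$.
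The choice of $h$ therefore implies $O''\subseteq O_h$.

We now uncross the family $\{W_g:g\in O_h\}$.
Each member is an obstacle that contains $h$ and misses the tail of some link of $O$.
Suppose that two members $W,W'$ satisfy $S\not\subseteq W\cup W'$.
Then $W\cup W'$ is a cut.
It does not contain $X$, since otherwise it would contain $S$.
Hence it is not in $\cD(K)$, and~\eqref{eq:submodular} gives $d_H(W\cap W')\le\lambda$.
So $W\cap W'$ is again an obstacle that contains $h$ and misses the tail of a link of $O$, and we replace $W$ and $W'$ by it.
This process ends with obstacles $W_1,\dots,W_m$ such that $S\subseteq W_i\cup W_j$ for $i\ne j$ and $X''=X'\cap W_1\cap\dots\cap W_m$.

Let $H'$ be obtained from $H$ by deleting the links of $O\setminus O''$.
By~\eqref{eq:start}, $d_{H'}(X')\le\lambda-1+|O''|$.
Put $X_0:=X'$, and for $1\le i\le m$ put $X_i:=X_{i-1}\cap W_i$ and $M_i:=X_{i-1}\cup W_i$.
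The set $M_i$ is a cut, because it contains $h$ and misses the tail of a link of $O$.
It also contains $Z_S$.
Indeed, a vertex of $Z_S\setminus W_i$ lies in $X\cap Z\subseteq X'$ and in every $W_j$ with $j\ne i$, and hence in $X_{i-1}$.
Since $Z$ is a terminal set, it follows that $d_G(M_i)\ge\lambda$.

Let $o_i$ be the number of links of $O''$ whose tails lie outside $W_i$.
These links enter $M_i$, so $d_{H'}(M_i)\ge\lambda+o_i$.
By~\eqref{eq:submodular},
\[
d_{H'}(X_i)\le d_{H'}(X_{i-1})+d_{H'}(W_i)-d_{H'}(M_i)\le d_{H'}(X_{i-1})-o_i .
\]
Each $g\in O''\subseteq O_h$ has its tail outside $W_g$, and hence outside some $W_i$.
Thus $\sum_i o_i\ge|O''|$, and $d_{H'}(X'')\le\lambda-1$.
The deleted links have their heads outside $X''$, so $d_H(X'')\le\lambda-1$ as well.
Since $h\in X''\subsetneq X$, the set $X''$ is a member of $\cD(K)$ smaller than $X_K$, a contradiction.
\end{proof}

Let $g=xy$ be given by the claim, and consider $W\in\cD(K\setminus\{g\})$.
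If $g$ does not enter $W$, then $W\in\cD(K)$.
Otherwise $d_H(W)\le\lambda$ and $W$ is not an obstacle, so $W\cup X$ is a cut.
The set $W\cap X$ contains $y$ and misses $x$.
It is thus a cut strictly inside $X$, and $d_H(W\cap X)\ge\lambda$.
Consequently,
\[
\lambda-1\le d_H(W\cup X)\le d_H(W)+(\lambda-1)-\lambda\le\lambda-1 .
\]
Hence $d_H(W)=\lambda$ and $W\cup X\in\cD(K)$.

In both cases, $W$ has value $\lambda-1$ in $H-g$, contains $y$, and is contained in $Y_K$.
The pair $(u,y)$ with any $u\in S\setminus Y_K$ therefore enters all members of $\cD(K\setminus\{g\})$.
Since $\cD(K)\subseteq\cD(K\setminus\{g\})$, the lemma follows.
\end{proof}

\paragraph{Locating the ends.}
The algorithm will collect a family $\cC$ of cuts $C$ with $d_G(C)<\lambda+N$.
We call these the \emph{known cuts}.
A pair $(x,y)$ is \emph{$(a,b)$-blocked} if some known cut is both an $(x,y)$-set and an $(a,b)$-set.
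In the reversed instance, the known cuts are the complements of the members of $\cC$.
So $(x,y)$ is $(a,b)$-blocked exactly when $(y,x)$ is $(b,a)$-blocked in the reversed instance.

Let $X\in\cD(\emptyset)$ and $v\in X$.
A \emph{head anchor} of $(X,v)$ is a triple $(s,Z',\cA)$ with $s\in Z_S\setminus X$, $Z'=X\cap Z$, $\cA\subseteq\cC$, and $|\cA|\le k$, such that the following conditions hold for $U:=Z'\cup\bigcup_{C\in\cA}C$.
\begin{enumerate}
\item[(A1)] Every $C\in\cA$ meets $X\cap T$ and contains neither $s$ nor $v$.
\item[(A2)] Every set $X'$ with $U\cap X\subseteq X'\subsetneq X$ satisfies $d_G(X')>d_G(X)$.
\end{enumerate}
For $R\subseteq V\setminus U$, call $W$ \emph{admissible} if $U\subseteq W\subseteq V\setminus(R\cup\{s\})$.
Let $\mu(R)$ be the minimum of $d_G(W)$ over admissible sets $W$.
By~\eqref{eq:submodular}, there is a unique inclusion-minimal minimizer $W(R)$, and one maximum flow finds it.
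Define the \emph{head region}
\[
B(R):=Z'\cup\bigl(W(R)\setminus U\bigr).
\]
Note that $B(R)$ can be computed from the triple and $R$, without knowing $X$ or $v$.

\begin{lemma}
\label{lem:region}
Fix a head anchor of $(X,v)$.
Start with $R=\emptyset$, and repeatedly add to $R$ an arbitrary vertex of $B(R)\setminus X$.
Then $v\in B(R)$ at all times, and at most $3k^3$ vertices are added.
\end{lemma}

\begin{proof}
Every vertex of $B(R)\setminus X$ lies in $W(R)\setminus(X\cup U)$, so $R$ stays disjoint from $X\cup U$.
Hence $X\cup W(R)$ is admissible, and its value is at least $d_G(W(R))$.
By~\eqref{eq:submodular}, $d_G(X\cap W(R))\le d_G(X)$, and (A2) forces $X\subseteq W(R)$.
Since $v\in X$ lies in no member of $\cA$, we obtain $v\in B(R)$.

Adding a vertex of $W(R)$ to $R$ strictly increases $\mu(R)$, because all minimizers contain $W(R)$.
It remains to bound the range of $\mu$.
Every admissible set contains $X\cap Z_T\ne\emptyset$ and misses $s$, so $\mu(R)\ge\lambda-k$ by~\eqref{eq:lower}.
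For the upper bound, build the admissible set $X\cup U$ from $X$ by adding the members of $\cA$ one at a time.
By (A1), the intersection of the next member with the current set is a cut.
So by~\eqref{eq:submodular} and~\eqref{eq:lower}, each step raises $d_G$ by at most $N+k$.
Thus $\mu(R)<\lambda+k(N+k)$, and at most $k+k(N+k)\le3k^3$ vertices are added.
\end{proof}

For $Y\in\cD(\emptyset)$ and $u\notin Y$, a \emph{tail anchor} of $(Y,u)$ is a head anchor of $(V\setminus Y,u)$ in the reversed instance.
We write $A(R')$ for its regions.
By Lemma~\ref{lem:region}, if we start with $R'=\emptyset$ and repeatedly add a vertex of $A(R')\cap Y$, then $u\in A(R')$ at all times and at most $3k^3$ vertices are added.

\paragraph{Extracting a route.}
A \emph{route} is a nonempty sequence $(u_1v_1,\dots,u_rv_r)$ of links.
Its \emph{$i$th gap}, for $1\le i<r$, is the pair $(v_i,u_{i+1})$.
We do not require $G$ to contain a path across a gap.

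\begin{lemma}
\label{lem:route}
Let $F$ be an inclusion-minimal feasible set with $1\le|F|\le k$, and let $\cC$ be any family of known cuts.
There is a route $P=(f_1,\dots,f_r)$ of distinct links $f_i=u_iv_i$ of $F$ such that $K:=F\setminus\{f_1,\dots,f_r\}$ is almost feasible.
Moreover, there are an index $c\in\{1,\dots,r\}$ and terminals $t\in Z_T\cap X_K$ and $s_1,\dots,s_{r-1}\in Z_S\setminus X_K$ with the following properties.
\begin{enumerate}
\item[(i)] We have $v_r\in X_K$ and $u_1\notin Y_K$. The pair $(X_K,v_r)$ has a head anchor, and $(Y_K,u_1)$ has a tail anchor.
\item[(ii)] For $1\le i<r$, the $i$th gap of $P$ is not $(s_i,t)$-blocked.
\item[(iii)] For $1\le i<r$, if $W\in\cD(K)$ is entered by no link $f_j$ with $j\le\min\{i,c-1\}$, then $s_i\notin W$.
\end{enumerate}
\end{lemma}

\begin{proof}
Start with a route consisting of any one link $f\in F$, and put $K_0:=F\setminus\{f\}$.
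By the minimality of $F$, the set $K_0$ is almost feasible, and $f$ enters all members of $\cD(K_0)$.
Fix $s\in Z_S\setminus Y_{K_0}$.
We extend the route first forwards and then backwards.
Throughout, $K$ denotes the set of links of $F$ outside the current route.
It remains almost feasible, the last head stays in $X_K$, and the first tail stays outside $Y_K$.

Let $v$ be the last head of the current route, and put $X:=X_K$.
Let $\cC_v$ consist of the known cuts that meet $X\cap Z_T$ and contain neither $s$ nor $v$.
For every link of $K$ whose tail lies in a member of $\cC_v$, select one such member.
Let $\cA$ be the selected family, and put $U:=(X\cap Z)\cup\bigcup_{C\in\cA}C$.
Then $|\cA|\le k$ and (A1) holds.
If (A2) also holds, then $(s,X\cap Z,\cA)$ is a head anchor of $(X,v)$, and we stop extending forwards.

Otherwise, apply Lemma~\ref{lem:splitting} to a set $X'$ that violates (A2), and append the resulting link $xy$ to the route.
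Since $x\in X\setminus X'$, we have $x\notin U$, and so $x$ lies in no member of $\cC_v$.
The new gap $(v,x)$ is therefore not $(s,b)$-blocked for any $b\in X\cap Z_T$.
This step leaves $Y_K$ unchanged and does not enlarge $X_K$.
It also removes a link from $K$, so the forward extension stops eventually.

Let $K_1$ be the value of $K$ at that point, and fix $t\in Z_T\cap X_{K_1}$.
As $t$ belongs to all earlier sets $X_K$, no gap created so far is $(s,t)$-blocked.
Also, $Y_{K_1}=Y_{K_0}$ misses $s$.

Now run the same procedure in the reversed instance, with $t$ in the role of $s$.
It prepends links to the route, leaves $X_K$ unchanged, and does not shrink $Y_K$.
It stops when $Y_K$ and the first tail have a tail anchor.
The head anchor remains valid because $X_K$ and the last head have not changed, which proves~(i).
Fix $s^*\in Z_S\setminus Y_K$ for the final $K$.
By the mirror image of the argument above, no gap created by prepending is $(s^*,t)$-blocked.

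Let $c$ be the position of $f$ in the final route.
Put $s_i:=s^*$ for $i<c$ and $s_i:=s$ for $i\ge c$.
Both terminals lie outside $X_K$, and (ii) holds.
For $i<c$, property (iii) follows from $s^*\notin Y_K$.
For $i\ge c$, note that $K_1=K\cup\{f_1,\dots,f_{c-1}\}$.
A set $W$ as in (iii) thus belongs to $\cD(K_1)$, so it is contained in $Y_{K_1}$ and misses $s$.
\end{proof}

\section{Fixed-parameter algorithms}
\label{sec:algorithms}

We first show how to replace the route of Lemma~\ref{lem:route}, and then turn the replacement into an algorithm.

\subsection{Replacing a route}
\label{subsec:replacement}

Given link sets $E_1,\dots,E_r$, an \emph{$E$-route} is a route of length $r$ whose $i$th link belongs to $E_i$ for each $i$.

\begin{lemma}
\label{lem:flow}
Let $E_1,\dots,E_r\subseteq L$ with $1\le r\le k$, let $t\in T$, and let $s_1,\dots,s_{r-1}\in S\setminus\{t\}$.
Suppose that, for each $i<r$, the maximum number $\nu_i$ of edge-disjoint $s_i$-to-$t$ paths in $G$ is less than $\lambda$.
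In polynomial time, we can find one of the following.
\begin{enumerate}
\item[(a)] A list of $N$ $E$-routes, possibly with repetitions, such that for every $i<r$ and every $(s_i,t)$-set $W$ with $d_G(W)<\lambda$, the $i$th gap enters $W$ for at most $k-1$ of the routes.
\item[(b)] Sets $C_1,\dots,C_{r-1}\subseteq V$ such that every $E$-route has an index $i$ for which its $i$th gap enters $C_i$. Each $C_i\notin\{\emptyset,V\}$ is an $(s_i,t)$-set with $d_G(C_i)<\lambda+N$.
\end{enumerate}
\end{lemma}

\begin{proof}
We build a network with a source $\alpha$, a sink $\omega$, and layers $1,\dots,r-1$.
Layer $i$ is a copy of $G$ with unit capacities, in which the edges of $\nu_i$ edge-disjoint $s_i$-to-$t$ paths are reversed.
To this layer we add edges of infinite capacity from $t$ to all vertices and from all vertices to $s_i$.
These extra edges enter no $(s_i,t)$-set, and each of the $\nu_i$ paths enters such a set once more than it leaves it.
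Hence, within layer $i$, the capacity entering an $(s_i,t)$-set $W$ is $d_G(W)-\nu_i$.
The capacity entering any other set $W\notin\{\emptyset,V\}$ is infinite.

For $1\le i\le r$ and each link $xy\in E_i$, add an edge of infinite capacity from $x$ in layer $i-1$ to $y$ in layer $i$.
Here every vertex of layer $0$ stands for $\alpha$, and every vertex of layer $r$ stands for $\omega$.

Suppose that there is an integral flow of value $N$.
Decompose it into $N$ paths, discarding cycles.
Each path visits the layers in order and so defines an $E$-route.
If the $i$th gap of this route enters an $(s_i,t)$-set $W$, then the path uses an edge of layer $i$ that enters $W$.
By~\eqref{eq:lower}, $\nu_i\ge\lambda-k$.
So if $d_G(W)<\lambda$, this happens for at most $d_G(W)-\nu_i\le k-1$ paths, and we obtain~(a).

Otherwise, there is a set of network vertices that contains $\omega$, misses $\alpha$, and has entering capacity less than $N$.
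Let $C_i$ be its part in layer $i$.
If $C_i\notin\{\emptyset,V\}$, then $C_i$ is an $(s_i,t)$-set and $d_G(C_i)<\nu_i+N<\lambda+N$.
Follow an $E$-route from $\alpha$ to $\omega$.
None of its links enters the chosen set, since they have infinite capacity, so one of its gaps does.
This gives~(b).
\end{proof}

In outcome (a), it may happen that no single route can replace $P$.
However, we can combine links from different routes.

\begin{lemma}
\label{lem:replacement}
Let $P=(f_1,\dots,f_r)$, $K$, $c$, $t$, and $s_1,\dots,s_{r-1}$ be as in Lemma~\ref{lem:route}.
Consider $N$ routes of length $r$ that satisfy Lemma~\ref{lem:flow}(a), have their first tails outside $Y_K$, and have their last heads in $X_K$.
Call a link \emph{available at position $i$} if it is the $i$th link of one of these $N$ routes, or if $i<c$ and it equals $f_i$.
Then there are links $e_1,\dots,e_r$, with $e_i$ available at position $i$, such that every member of $\cD(K)$ is entered by some $e_i$.
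\end{lemma}

\begin{proof}
Suppose not.
For $0\le i\le r$, an \emph{$i$-choice} is a sequence $\sigma=(e_1,\dots,e_i)$ of links available at their respective positions.
Every $i$-choice extends to an $r$-choice, so some member of $\cD(K)$ is entered by no link of $\sigma$.
The members with this property are closed under union; let $Y_\sigma$ be the largest one.
Let $W_i$ be the intersection of the sets $Y_\sigma$ over all $i$-choices $\sigma$.
Then $W_i\in\cD(K)$ and $W_0=Y_K$.
We make two observations.

First, if $e=xy$ is available at position $i$ and $x\notin W_{i-1}$, then $y\notin W_i$.
To see this, take an $(i-1)$-choice $\sigma$ with $x\notin Y_\sigma$.
The set $Y_{(\sigma,e)}\subseteq Y_\sigma$ misses $x$ and is not entered by $e$, so it misses $y$.

Second, $W_i$ is an $(s_i,t)$-set with $d_G(W_i)<\lambda$ for $1\le i<r$.
Indeed, $t\in X_K\subseteq W_i$.
Some $i$-choice $\sigma$ has $e_j=f_j$ for all $j\le\min\{i,c-1\}$, and Lemma~\ref{lem:route}(iii) gives $s_i\notin Y_\sigma\supseteq W_i$.

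By the second observation and Lemma~\ref{lem:flow}(a), at most $(r-1)(k-1)<N$ of the routes have an index $i$ for which the $i$th gap enters $W_i$.
Take a route $(x_1y_1,\dots,x_ry_r)$ with no such index.
We have $x_1\notin W_0$.
The first observation shows that $x_i\notin W_{i-1}$ implies $y_i\notin W_i$.
For $i<r$, the choice of the route shows that $y_i\notin W_i$ implies $x_{i+1}\notin W_i$.
By induction, $y_r\notin W_r$.
This contradicts $y_r\in X_K\subseteq W_r$.
\end{proof}

\subsection{The branching algorithm}
\label{subsec:branching}

\begin{lemma}
\label{lem:candidates}
Suppose that $\emptyset$ is not feasible and that we are given a terminal set $Z$ with $|Z|\le2k+2$.
In $\Ostar{2^{O(k^7\log k)}}$ time, we can mark at most $2^{O(k^7\log k)}$ links such that, if a solution exists, then some solution contains a marked link.
\end{lemma}

\begin{proof}
If~\eqref{eq:lower} fails, we mark nothing.
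Otherwise we run the procedure below and explore all outcomes of its guesses.
A link is marked if some branch marks it.

Start with $\cC=\emptyset$, and perform at most $k^2(2k+2)^2+1$ \emph{phases} of the following form.
\begin{enumerate}
\item Guess $r\le q$, list indices $j_1,\dots,j_r$, and terminals $s_1,\dots,s_{r-1}\in Z_S$ and $t\in Z_T$.
Also guess two triples, to serve as a head anchor and a tail anchor.
Each triple consists of a terminal, a subset of $Z$, and at most $k$ known cuts.
Set $R:=R':=\emptyset$.
\item Compute the regions $B(R)$ and $A(R')$.
Set $E_i:=L_{j_i}$ for all $i$.
Delete from $E_1$ the links with tails outside $A(R')$, and from $E_r$ the links with heads outside $B(R)$.
Apply Lemma~\ref{lem:flow}.
\item In outcome (a), mark all links of the $N$ routes.
Guess one of the routes, and guess whether to add its last head to $R$ or its first tail to $R'$.
Return to step~2.
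\item In outcome (b), guess an index $i$ with $C_i\notin\{\emptyset,V\}$, add $C_i$ to $\cC$, and end the phase.
\end{enumerate}
A branch is abandoned if it tries to execute step~2 more than $6k^3+1$ times in one phase.
It is also abandoned if a region is undefined, the hypothesis of Lemma~\ref{lem:flow} fails, or no guess is available.

Every set added to $\cC$ is a cut of value less than $\lambda+N$, as required of known cuts, and $|\cC|=O(k^4)$.
Step~1 thus has $2^{O(k\log k)}$ outcomes, step~3 has $2N$, and step~4 has at most $k$.
One phase has $2^{O(k^3\log k)}$ outcomes, and there are $O(k^4)$ phases.
This proves the bounds on the time and on the number of marked links.

For correctness, suppose that a solution exists but no solution contains a marked link.
Fix an inclusion-minimal solution $F$ with its injection $\iota$.
Feasible subsets of solutions are solutions, so $F$ is an inclusion-minimal feasible set.
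We describe a branch that leads to a contradiction.

At the start of a phase, apply Lemma~\ref{lem:route} to $F$ and the current $\cC$.
In step~1, guess the resulting length $r$, terminals, and anchors, together with $j_i=\iota(f_i)$.
The hypothesis of Lemma~\ref{lem:flow} holds, since $X_K$ is an $(s_i,t)$-set with $d_G(X_K)<\lambda$.
We will add to $R$ only vertices of $B(R)\setminus X_K$, and to $R'$ only vertices of $A(R')\cap Y_K$.
By Lemma~\ref{lem:region} and its mirror image, $P$ is then an $E$-route in every execution of step~2, and at most $6k^3$ additions take place.

Consider outcome (a), and suppose that all $N$ routes have their first tails outside $Y_K$ and their last heads in $X_K$.
Take $e_1,\dots,e_r$ from Lemma~\ref{lem:replacement}.
Each $e_i$ is marked or equals $f_i$, so it is not in $K$.
Every member of $\cD(K)$ lacks exactly one edge, and hence $F':=K\cup\{e_1,\dots,e_r\}$ is feasible.
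Since $e_i\in L_{\iota(f_i)}$ for all $i$, the set $F'$ is a solution; a link that occurs several times among the $e_i$ keeps any one of its indices.
But $F'$ contains the marked link $e_c$, contrary to our assumption.
So some route has its last head in $B(R)\setminus X_K$ or its first tail in $A(R')\cap Y_K$, and we guess this vertex in step~3.

It follows that the phase reaches outcome (b) within $6k^3+1$ executions of step~2.
As $P$ is an $E$-route, there is an index $i$ such that its gap $(v_i,u_{i+1})$ enters $C_i$.
We guess this index.
The gap is now $(s_i,t)$-blocked, and by Lemma~\ref{lem:route}(ii) it was not before.

Count the quadruples $(f,g,a,b)\in F\times F\times Z\times Z$ such that the pair formed by the head of $f$ and the tail of $g$ is $(a,b)$-blocked.
Our branch completes all $k^2(2k+2)^2+1$ phases, and each of them increases this count.
There are at most $k^2(2k+2)^2$ quadruples, which is the desired contradiction.
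\end{proof}

\listtheorem*

\begin{proof}[Proof of Theorem~\ref{thm:list}]
First assume that a terminal set $Z$ with $|Z|\le2k+2$ is given.
If $\emptyset$ is feasible, return it.
Otherwise, reject if no list remains, and apply Lemma~\ref{lem:candidates} if some list does.
Branch over all marked links $e$ and all indices $i$ with $e\in L_i$.
In each branch, add $e$ to $G$, remove $e$ from $L$ and from all lists, discard the list $L_i$, and recurse.
A solution of the new instance together with $e$ solves the old instance.
Conversely, Lemma~\ref{lem:candidates} ensures that if the old instance has a solution, then so does one of the new instances.
Adding edges to $G$ keeps $Z$ a terminal set.
The recursion has depth at most $k$, so it takes $\Ostar{2^{O(k^8\log k)}}$ time.

It remains to supply $Z$.
Reject if $L$ is not feasible.
Write $L=\{e_1,\dots,e_m\}$, and let $G_i$ be $G$ with new copies of $e_{i+1},\dots,e_m$ added as ordinary edges.
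We solve the instances on $G_0,\dots,G_m=G$ in this order, always with the original links and lists.
For $G_0$, the empty set is a solution.
Given a solution $F$ for $G_{i-1}$, every cut of value less than $\lambda$ in $G_i$ is entered by $e_i$ or by a link of $F$.
The at most $2k+2$ endpoints of these links therefore form a terminal set for $G_i$, and the algorithm above applies.
If some $G_i$ has no solution, then neither does its subgraph $G$.
\end{proof}

\subsection{Edge-connectivity, vertex-connectivity, and weights}
\label{subsec:applications}

\maintheorem*

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For the edge version, apply Theorem~\ref{thm:list} with $S=T=V(G)$ and $L_1=\dots=L_k=L$.

For the vertex version, we use the standard vertex-splitting construction (see~\cite{frank1995}).
Reject if $|V(G)|\le\lambda$.
Loops and parallel edges do not affect vertex-connectivity, so we may assume that $G+L$ is simple.
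By Menger's theorem, $G+F$ is then $\lambda$-vertex-connected exactly when it has $\lambda$ distinct, internally vertex-disjoint $u$-to-$v$ paths for all $u\ne v$.

Replace each vertex $v$ by two vertices $v^-$ and $v^+$, joined by one edge $v^-v^+$ and $\lambda$ parallel edges $v^+v^-$.
Replace each edge or link $uv$ by an edge or link $u^+v^-$, respectively.
Let $S:=\{v^+:v\in V(G)\}$ and $T:=\{v^-:v\in V(G)\}$.
The parallel edges satisfy the requirement from $v^+$ to $v^-$.

The edge $x^-x^+$ is the only edge that leaves $x^-$ and the only edge that enters $x^+$.
A simple path that uses an edge $x^+x^-$ must therefore start at $x^+$ and end at $x^-$.
Thus, for $u\ne v$, no simple $u^+$-to-$v^-$ path uses the parallel edges.
Families of edge-disjoint simple $u^+$-to-$v^-$ paths then correspond to families of distinct, internally vertex-disjoint $u$-to-$v$ paths.
Hence a link set is feasible in the new instance if and only if it makes $G$ $\lambda$-vertex-connected.
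Apply Theorem~\ref{thm:list} with all $k$ lists equal to the link set.
\end{proof}

\weighttheorem*

\begin{proof}[Proof of Theorem~\ref{thm:weights}]
Use the preceding reductions, keeping a lightest link whenever parallel links are removed.
Let $\{f_1,\dots,f_q\}$ be an optimal augmentation.
We guess $q\le k$ and thresholds $\tau_1,\dots,\tau_q$, and apply Theorem~\ref{thm:list} with $L_i:=\{e\in L:w(e)\le\tau_i\}$.
We return the lightest solution over all guesses.
If $\tau_i\ge w(f_i)$ for all $i$, then a solution exists, and every solution has weight at most $\sum_i\tau_i$.

For the exact algorithm, guess $\tau_i=w(f_i)$ among the $p$ possible values.
For the approximation, we may assume $q\ge1$.
Guess $M:=\max_i w(f_i)$, which has at most $|L|$ possible values.
If $M=0$, take all thresholds equal to zero.
Otherwise put $\delta:=\varepsilon M/k$ and guess $\tau_i=\delta\lceil w(f_i)/\delta\rceil$.
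Each threshold has at most $\lceil k/\varepsilon\rceil+1\le2k(1+1/\varepsilon)$ possible values, and
$\sum_i\tau_i\le\mathrm{opt}+\varepsilon M\le(1+\varepsilon)\mathrm{opt}$.
\end{proof}

\section{Conclusion}
\label{sec:conclusion}

We showed that directed edge- and vertex-connectivity augmentation are fixed-parameter tractable in the number of links, whatever the target connectivity.
For $\lambda=1$, Koana and Kumabe~\cite{koana2026strong} achieve three things that our method does not: a single-exponential running time, a polynomial kernel, and exact optimization with arbitrary weights.
It would be interesting to know which of these extend to arbitrary digraphs and arbitrary $\lambda$.
For weights, the difficulty lies in Lemma~\ref{lem:replacement}.
It combines links from several routes, and the combination may weigh more than each of the routes.

\section*{Declaration of generative AI use}
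The results and the text of this paper were produced by an AI system.

\end{document}
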